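\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\m}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{qF}{Question $(F)$}
\newtheorem*{qG}{Question $(F')$}
\newtheorem*{rmq*}{Remark}
\newtheorem{rmqs}[prop]{Remarks}

\title[One-cycles over a complete local ring]{One-cycles over a complete
local ring with finite residue field}
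\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a complete local domain of dimension at least~$2$ with finite
residue field of characteristic~$p$. We prove that the Chow group of
one-cycles of a regular connected scheme that is projective and surjective
over~$A$ is finitely generated. We deduce that $\CH_1(A)$ is finite when
$\dim A=3$, whatever the singularities and the characteristic of~$A$. In
higher dimension, $\CH_1(A)$ is the sum of a finite group and a $p$-group of
finite exponent, and it is finite if singularities can be resolved.
\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a complete noetherian local domain whose residue field is finite,
of characteristic~$p$. The Chow groups of~$\Spec A$ have in general
uncountably many generators and relations. Bass's finite generation
conjecture, which concerns rings of finite type over~$\Z$, does not apply to
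them. The group $\CH_0(A)$ is cyclic. The next one, $\CH_1(A)$, is also the
Chow group of zero-cycles of the punctured spectrum of~$A$, a Jacobson scheme
whose closed points have local fields as residue fields.

When $A$ is normal of dimension~$2$, the group $\CH_1(A)$ is the divisor class
group, and it is finite. This goes back to the work of Artin~\cite{artin} and
Lipman~\cite{lipman69} on surface singularities. Saito~\cite{saito} made it
part of an arithmetic duality theory for such rings. The global counterpart of
this fact is the finiteness of the class group of a number field, which
Bloch~\cite{bloch} and Kato and Saito~\cite{katosaito} extended to zero-cycles
on arithmetic schemes of higher dimension. One is led to the following two
local questions.

\begin{qF}
Is $\CH_1(A)$ finite as soon as $\dim A\geq 2$?
\end{qF}

\begin{qG}
Suppose that $\dim A\geq 2$, and let $X$ be a regular connected scheme,
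projective and surjective over~$A$. Is $\CH_1(X)$ finitely generated?
\end{qG}

\begin{rmq*}
The hypothesis on $\dim A$ is essential in~$(F')$. If $X$ is an elliptic curve
over~$\Z_p$, then $\CH_1(X)=\Pic(X)$ is uncountable.
\end{rmq*}

Three lines of work come close to these questions. Kurano~\cite{kurano}
introduced numerical equivalence on the Chow groups of a local ring and proved
a finiteness theorem for the quotient. This does not detect torsion, and
$\CH_1(A)$ is a torsion group by the two-dimensional case
(Lemma~\ref{lem:torsion} below). Over a henselian discrete valuation ring with
finite residue field, Saito and Sato~\cite{saitosato} proved that $\CH_1(X)/n$
is finite for $n$ prime to~$p$, when $X$ is regular, projective and flat and
its reduced special fibre has simple normal crossings. Kerz, Esnault and
Wittenberg~\cite{kew} described this group in terms of the special fibre.
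Finally, descent for the $K$-theory of blow-ups (Krishna and
Srinivas~\cite{krishnasrinivas}, Kerz, Strunk and Tamme~\cite{kst}) compares
the Grothendieck group of a resolution with that of a thickened exceptional
locus. This gives another approach to~$(F)$ for isolated singularities of
dimension~$3$. For non-isolated singularities, however, the exceptional locus
is not of finite type over~$\Z$, and in higher dimension the passage from Chow
groups to Grothendieck groups may lose torsion.

In this article we answer Question~$(F')$ in the affirmative, in every
dimension, with integral coefficients and with no hypothesis on the special
fibre (Theorem~\ref{th:regular}). Equal and mixed characteristic are treated
together. We then answer Question~$(F)$ for all rings of dimension~$3$
(Corollary~\ref{cor:three}). In dimension at least~$4$ our answer to~$(F)$ is
incomplete. We show that $\CH_1(A)$ has finite exponent and that its
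prime-to-$p$ part is finite (Theorem~\ref{th:general}), but we prove the
finiteness of its $p$-primary part only under resolution of singularities
(Theorem~\ref{th:resolution}).

The proofs have two parts. To a curve $Z\subset X$ not contained in the
special fibre we attach a multiplicity~$\mu(Z)$. We first show that curves of
bounded multiplicity fall into finitely many rational equivalence classes.
Such curves form a compact family, and their class is locally constant, because
a line bundle on a surface that is generically finite over its image in
$\Spec A$ is determined by its restriction to an infinitesimal neighbourhood of
the special fibre. This is where the hypothesis $\dim A\geq 2$ is used. We
then show that a curve of multiplicity~$\mu$ is rationally equivalent to a
combination of curves of multiplicity~$O(\log\mu)$. For this we place it on
the inverse image of a rational curve of degree~$\mu$ under a finite morphism
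$X\to\PP^d_A$, and we apply Weil's estimate for character sums. The idea of
lowering the degree of a point by means of an interpolating rational curve is
taken from Deligne's work on $\ell$-adic sheaves over finite
fields~\cite{deligne}, \cite{esnaultkerz}.

Section~\ref{sec:prelim} fixes the notation, states the theorems and collects
three lemmas. Curves of bounded multiplicity are treated in
\S\ref{sec:bounded}. In \S\ref{sec:reduction} we reduce the theorems to a
single statement about curves that specialise to regular points, and we prove
that statement in~\S\ref{sec:proof}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}
\label{sec:notation}

Throughout, $R$ is a complete noetherian local ring with maximal ideal~$\m$
and finite residue field~$\F$, of cardinality~$q$ and characteristic~$p$. We
put $U=\Spec R\setminus\{\m\}$. For an $R$-scheme~$X$ we put
$X^\circ=X\times_{\Spec R}U$ and $X_N=X\otimes_RR/\m^N$, so that $X_1$ is the
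special fibre. A projective $R$-scheme with finite special fibre is finite
over~$R$, hence is a finite disjoint union of local schemes.

Let $X$ be projective over~$R$. A \emph{curve} (resp.\ a \emph{surface})
in~$X$ is an integral closed subscheme of Krull dimension~$1$ (resp.~$2$). The
group $\CH_1(X)$ is the free abelian group on the curves of~$X$, modulo the
divisors of rational functions on the surfaces of~$X$. We use proper
push-forward and the action of line bundles on cycles as in
\cite[Chapter ``Chow Homology and Chern Classes'']{stacks}. If $X$ is
integral, its local rings at closed points all have dimension $\dim X$.

A curve is \emph{vertical} if it is contained in~$X_1$, and \emph{horizontal}
otherwise. The quotient of $\CH_1(X)$ by the classes of vertical curves is
$\CH_0(X^\circ)$. In particular $\CH_1(R)=\CH_0(U)$. A horizontal curve~$Z$ is
finite over~$R$, so it has a single closed point, which we call its
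\emph{centre}. We say that $Z$ has \emph{regular centre} if $X$ is regular at
that point. The normalisation of~$Z$ is the spectrum of a complete discrete
valuation ring~$O_Z$, finite over~$R$. The \emph{multiplicity} of~$Z$ is
\[
\mu(Z)=\dim_\F O_Z/\m O_Z .
\]
The image of a horizontal curve~$Z$ under a morphism of projective $R$-schemes
is a horizontal curve whose multiplicity divides~$\mu(Z)$.

The $\F$-algebra $O_Z/\m O_Z$ has the form $\F(\alpha)[z]/(z^e)$, so it is
generated by $\alpha+z$. By Nakayama's lemma, there is $\theta\in O_Z$ such
that
\begin{equation}
\label{eq:theta}
O_Z=R+R\theta+\dots+R\theta^{\mu(Z)-1}.
\end{equation}
Thus $\theta$ embeds $\Spec O_Z$ in $X\times_R\PP^1_R$ as a \emph{regular}
horizontal curve, of multiplicity $\mu(Z)$, whose push-forward to~$X$ is~$Z$.

We shall consider the following condition on an $R$-scheme~$X$:
\begin{itemize}
\item[$(*)$] $X$ is integral and projective over~$R$, and its image in
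$\Spec R$ has dimension at least~$2$.
\end{itemize}
Suppose that $(*)$ holds and put $d=\dim X-1$. Then $\dim X_1\leq d$, and the
fibres of $X^\circ\to U$ have dimension at most~$d-1$. Indeed, the closure of
the fibre over a closed point of~$U$ is a proper closed subset of~$X$ lying
over a curve of~$\Spec R$, and the case of the other fibres follows by
semicontinuity.

\subsection{Main statements}

\begin{thm}
\label{th:regular}
Let $X$ be a regular scheme satisfying~$(*)$. Then $\CH_1(X)$ is finitely
generated and $\CH_0(X^\circ)$ is finite.
\end{thm}

By a \emph{resolution} of an integral scheme~$Y$ we mean a proper birational
morphism from a regular integral scheme to~$Y$.

\begin{thm}
\label{th:resolution}
Let $A$ be a complete noetherian local domain of dimension at least~$2$ with
finite residue field. If every integral closed subscheme of~$\Spec A$ admits a
resolution, then $\CH_1(A)$ is finite.
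\end{thm}

\begin{thm}
\label{th:general}
Let $A$ be a complete noetherian local domain of dimension at least~$2$ with
finite residue field of characteristic~$p$. Then $\CH_1(A)$ is the direct sum
of a finite group and of a group killed by a power of~$p$.
\end{thm}

\begin{rmqs}
(i) Theorem~\ref{th:regular} does not extend to cycles of higher dimension.
If $R=\F[[x,y]]$ and $X$ is a constant elliptic curve over~$R$, then
$\CH_2(X)=\Pic(X)$ is uncountable.

(ii) The residue field cannot be replaced by~$\overline{\F}_p$. The completed
cone over a smooth plane cubic over~$\overline{\F}_p$ has infinite class group.

(iii) Theorem~\ref{th:regular} implies that the image of
$\CH_1(X_1)\to\CH_1(X)$ is finitely generated. It says nothing about
$\CH_1(X_1)$ itself.
\end{rmqs}

Let $G_0(A)$ denote the Grothendieck group of finitely generated $A$-modules.

\begin{cor}
\label{cor:three}
Let $A$ be a complete noetherian local domain of dimension~$3$ with finite
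residue field. Then $\CH_1(A)$ is finite. If $A$ is normal, the map
$G_0(A)\to\Z\oplus\Cl(A)$ given by the rank and the determinant has finite
kernel.
\end{cor}

\begin{proof}
By Cossart and Piltant~\cite[Theorem~1.1]{cp}, every integral separated
quasi-excellent noetherian scheme of dimension at most~$3$ admits a
resolution, so Theorem~\ref{th:resolution} applies. The kernel in question is
generated by the modules of dimension at most~$1$. It is therefore an
extension of a quotient of $\CH_1(A)$ by a quotient of the finite group
$\CH_0(A)$.
\end{proof}

\subsection{A finite determinacy lemma for line bundles}

Let $Y$ be a projective $R$-scheme with $\dim Y_1\leq 1$. The functor
$H^1(Y,-)$ is right exact on coherent sheaves, so that
\begin{equation}
\label{eq:rightexact}
H^1(Y,\cF)\otimes_RR/\m^N=H^1(Y,\cF/\m^N\cF)
\end{equation}
for every coherent sheaf~$\cF$ and every~$N$.

\begin{lem}
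\label{lem:determinacy}
Suppose moreover that $Y^\circ$ is finite over~$U$. Then for all large
enough~$N$, the following holds: if $Y'$ is a projective $R$-scheme such that
$Y'_N\simeq Y_N$ over~$R$, the map $\Pic(Y')\to\Pic(Y'_N)$ is injective.
\end{lem}

\begin{proof}
The $R$-module $M=H^1(Y,\m\cO_Y)$ is finitely generated and supported at~$\m$.
Take any $N\geq 2$ such that $\m^{N-2}M=0$. Let $L$ be a line bundle on~$Y'$
that is trivial on~$Y'_N$, and put $M'=H^1(Y',\m L)$.
By~\eqref{eq:rightexact},
\[
M'/\m^{N-1}M'=H^1(Y',\m L/\m^NL)\simeq H^1(Y,\m\cO_Y/\m^N\cO_Y)=M .
\]
Hence $\m^{N-2}M'=\m^{N-1}M'$, and this module is zero by Nakayama's lemma.
The map $M'\to H^1(Y',\m L/\m^NL)$ is therefore bijective.

Let $\sigma$ be the restriction to~$Y'_1$ of a trivialisation of~$L$
on~$Y'_N$. The obstruction to lifting~$\sigma$ to~$Y'$ lies in~$M'$ and maps
to zero in $H^1(Y',\m L/\m^NL)$. So $\sigma$ lifts to a section of~$L$. This
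section has no zero on~$Y'_1$, hence none on~$Y'$.
\end{proof}

\subsection{Two lemmas on hypersurfaces and on ray class groups}

The first lemma is a variant, with a prescribed first-order term, of the
avoidance results of Gabber, Liu and Lorenzini~\cite{gll15}.

\begin{lem}
\label{lem:hypersurface}
Let $X$ be a projective $R$-scheme with a very ample sheaf~$\cO(1)$. Let
$Z\subset X$ be a horizontal curve with ideal~$\cI$ and centre~$s$, and
trivialise $\cO(1)$ near~$s$. Let $f\in\cI_s$. Let $T$ be a finite set of
closed points of~$X$ other than~$s$, and let $\mathcal Y$ be a finite set of
closed subschemes of~$X$. For all large enough~$e$, there is
$F\in H^0(X,\cI(e))$ such that:
\begin{enumerate}
\item[(a)] $F\equiv f$ modulo $\m_s\cI_s$;
\item[(b)] $F$ vanishes at no point of~$T$;
\item[(c)] if $Y\in\mathcal Y$ and the largest dimension of a fibre of
$Y^\circ\to U$ is $r\geq 1$, then the fibres of $Y^\circ\cap V(F)\to U$ have
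dimension at most $r-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For large~$e$, Serre vanishing gives a section $F_0$ satisfying (a) and~(b).
Let $G_1,\dots,G_k$ generate the $R$-module $\m H^0(X,\cI(e))$. For every
$b\in R^k$, the section $F_b=F_0+\sum b_jG_j$ again satisfies (a) and~(b). We
choose $b$ so that it satisfies~(c).

Fix $e_0$ such that $\cI(e_0)$ is globally generated, and suppose that
$e\geq e_0+\dim U$. Let $W$ be an integral subvariety of positive dimension of
a geometric fibre of $X^\circ\to U$. Some section of $\cI(e_0)$ is nonzero
on~$W$, and the sections of $\cO(e-e_0)$ span on~$W$ a space of dimension
greater than $e-e_0$. Moreover, some element of~$\m$ is invertible on~$W$.
Hence the $G_j$ span on~$W$ a space of dimension greater than $\dim U$.

Let $B\subset\A^k_U$ be the set of points $(u,b)$ at which the inequality
in~(c) fails for the fibre $Y_u\cap V(F_b)$, for some $Y\in\mathcal Y$. It is
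closed, by the semicontinuity of fibre dimension. By the previous paragraph,
its geometric fibres over~$U$ are finite unions of affine subspaces of
codimension greater than $\dim U$. Thus $\dim B\leq k-1$.

Let $t_1,\dots,t_k$ be the coordinates on~$\A^k_U$. The elements $b_1\in R$
such that $t_1-b_1$ vanishes on a given irreducible component of~$B$ form at
most one coset of a non-maximal prime ideal. Such a coset has Haar measure
zero in~$R$. So we may choose $b_1$ such that $B\cap V(t_1-b_1)$ is nowhere
dense in~$B$. Repeating this with $t_2,\dots,t_k$, we obtain $b\in R^k$
defining a section of $\A^k_U\to U$ that does not meet~$B$.
\end{proof}

The second lemma is a standard consequence of the Riemann hypothesis for
curves.

\begin{lem}
\label{lem:weil}
Let $\Gamma$ be a smooth, projective, geometrically connected curve of
genus~$g$ over a field with $Q$ elements, and let $\ff$ be an effective divisor
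on~$\Gamma$. Let $j\geq 1$ satisfy $Q^{j/2}>4g+2\deg\ff$. Then the ray class
group of~$\Gamma$ modulo~$\ff$ is generated by the closed points outside~$\ff$
of degree at most~$j+1$.
\end{lem}

\begin{proof}
The group is finitely generated, so it suffices to show that a
character~$\chi$ of finite order that kills these points is trivial. For
$i\in\{j,j+1\}$, put $S_i=\sum\deg(y)\,\chi(y)^{i/\deg(y)}$, where $y$ runs
over the closed points outside~$\ff$ of degree dividing~$i$. Then $S_i$ is the
number of $\F_{Q^i}$-points of~$\Gamma$ outside~$\ff$, so that
\[
S_i\geq Q^i+1-2gQ^{i/2}-\deg\ff>(2g+\deg\ff)\,Q^{i/2}.
\]
If $\chi$ were nontrivial on classes of degree~$0$, Weil's theorem would give
$|S_i|\leq(2g-2+\deg\ff)\,Q^{i/2}$ (see~\cite[Chapter~9]{rosen}). Hence
$\chi=\zeta^{\deg}$ for a root of unity~$\zeta$. As $S_j$ and $S_{j+1}$ are
positive, we have $\zeta^j=\zeta^{j+1}=1$.
\end{proof}

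\section{Horizontal curves of bounded multiplicity}
\label{sec:bounded}

\begin{thm}
\label{th:bounded}
Let $X$ satisfy~$(*)$ and let $\mu_0$ be an integer. The horizontal curves
of~$X$ with regular centre and with multiplicity at most~$\mu_0$ have only
finitely many classes in $\CH_1(X)$.
\end{thm}

The main point is the next proposition. We pass from one curve to the other by
changing one equation at a time, a device also used in~\cite{kew}.

\begin{prop}
\label{prop:constant}
Let $X$ satisfy~$(*)$, and let $Z\subset X$ be a regular horizontal curve with
regular centre. There is an integer~$N$ such that every horizontal curve
$Z'\subset X$ with $Z'_N=Z_N$ is rationally equivalent to~$Z$.
\end{prop}

\begin{proof}
Let $s$ be the centre of~$Z$, let $\cI$ be its ideal and let $d=\dim X-1$. The
ideal $\cI_s$ is generated by $d$ elements that are part of a regular system
of parameters. Applying Lemma~\ref{lem:hypersurface} repeatedly, we choose
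sections $F_i\in H^0(X,\cI(e_i))$, for $1\leq i\leq d$, with the following
properties.
\begin{enumerate}
\item[(i)] They generate $\cI_s$, and the maps
$H^0(X,\cO(e_i))\to H^0(Z,\cO(e_i))$ are onto.
\item[(ii)] For every $J\subset\{1,\dots,d\}$, the scheme
$Y_J=\bigcap_{j\in J}V(F_j)$ has special fibre of dimension at most $d-|J|$,
and its fibres over~$U$ have dimension at most $\max(0,d-1-|J|)$.
\end{enumerate}
At the $i$-th step we take for $\mathcal Y$ the set of the~$Y_J$ with
$J\subset\{1,\dots,i-1\}$. We let $T$ contain a point of each
positive-dimensional component of their special fibres. The case $J=\emptyset$
of~(ii) was noted in \S\ref{sec:notation}.

Put $Y^{(i)}=\bigcap_{j\neq i}V(F_j)$. By~(ii), Lemma~\ref{lem:determinacy}
applies to each~$Y^{(i)}$. Fix an integer $N\geq 2$ for which its conclusion
holds for all~$i$.

Let $Z'$ be a horizontal curve with $Z'_N=Z_N$. By~(i) and Nakayama's lemma,
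$H^0(X,\cO(e_i))$ surjects onto $H^0(Z',\cO(e_i))$. The restriction of $F_i$
to~$Z'$ lies in $\m^NH^0(Z',\cO(e_i))$. Hence there are sections
\[
F'_i\in F_i+\m^NH^0(X,\cO(e_i))
\]
that vanish on~$Z'$. For $0\leq i\leq d$, the scheme
$V(F'_1,\dots,F'_i,F_{i+1},\dots,F_d)$ is finite over~$R$ by~(ii). Let
$Z^{(i)}$ be its connected component containing~$s$. As $N\geq 2$, its
equations are part of a regular system of parameters at~$s$, so $Z^{(i)}$ is a
regular horizontal curve. In particular $Z^{(0)}=Z$ and $Z^{(d)}=Z'$.

Fix $i\geq 1$ and put $Y'=V(F'_1,\dots,F'_{i-1},F_{i+1},\dots,F_d)$. This
scheme is regular of dimension~$2$ at~$s$, and $Y'_N=Y^{(i)}_N$. The curves
$Z^{(i-1)}$ and $Z^{(i)}$ are Cartier divisors on~$Y'$ that meet $Y'_1$ only
at~$s$. Their local equations at~$s$ are $F_i$ and~$F'_i$, which are congruent
modulo~$\m^N$. The associated line bundles are therefore isomorphic on~$Y'_N$,
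hence on~$Y'$ by the choice of~$N$. Restricting them to the irreducible
component of~$Y'$ that contains~$s$, we find that $Z^{(i-1)}$ and $Z^{(i)}$ are
rationally equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bounded}]
After replacing $X$ with $X\times_R\PP^1_R$ and using~\eqref{eq:theta}, it
suffices to consider regular curves. Suppose that there is an infinite
sequence of pairwise inequivalent regular horizontal curves $Z^1,Z^2,\dots$,
with regular centres and with multiplicities at most~$\mu_0$.

For each~$N$, the coordinate ring of $(Z^j)_N$ has length $N\mu(Z^j)$ over~$R$.
As $\F$ is finite, $X_N$ has only finitely many closed subschemes of length at
most~$N\mu_0$. After passing to a subsequence, we may assume that for each~$N$
the subscheme $(Z^j)_N$ is independent of~$j$ for $j$ large. Denote it by
$\Spec O_N$, and let $s$ be its closed point.

The ring $O=\varprojlim O_N$ is a finite local $R$-algebra with
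$O/\m^NO=O_N$. By Nakayama's lemma, $Z=\Spec O$ is a closed subscheme of~$X$.
The maximal ideal of~$O$ is principal, because that of $O_2$ is, and $O$ has
infinite length. So $O$ is a discrete valuation ring, and $Z$ is a regular
horizontal curve whose centre~$s$ is a regular point of~$X$. By
Proposition~\ref{prop:constant}, the curve $Z^j$ is rationally equivalent
to~$Z$ for all large~$j$. This is a contradiction.
\end{proof}

\section{Reduction of Theorems~\ref{th:regular}, \ref{th:resolution}
and~\ref{th:general} to the study of curves with regular centre}
\label{sec:reduction}

\begin{prop}
\label{prop:reduction}
Theorems~\ref{th:regular}, \ref{th:resolution} and~\ref{th:general} follow from
the statement below.
\begin{itemize}
\item[$(P)$] For every $R$ and every $X$ satisfying~$(*)$, the horizontal
curves with regular centre generate a finitely generated subgroup of
$\CH_1(X)$.
\end{itemize}
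\end{prop}

We begin with a lemma that does not depend on~$(P)$.

\begin{lem}
\label{lem:torsion}
If $X$ satisfies~$(*)$, then $\CH_0(X^\circ)$ is a torsion group.
\end{lem}

\begin{proof}
Let $Z$ be a horizontal curve and let $d=\dim X-1$. By
Lemma~\ref{lem:hypersurface}, the curve $Z$ lies on an intersection of $d-1$
hypersurfaces whose restriction over~$U$ is finite. This intersection contains
a surface $\Sigma\supset Z$. The normalisation of~$\Sigma^\circ$ is the
punctured spectrum of a complete normal local domain~$A'$ of dimension~$2$,
finite over~$R$. It remains to recall why $\Cl(A')$ is torsion.

Let $Y\to\Spec A'$ be a projective resolution that is an isomorphism over the
punctured spectrum~\cite{lipman78}. The intersection form on its vertical
curves is negative definite~\cite[\S14]{lipman69}. So a positive multiple of
any divisor can be corrected by a vertical divisor so as to have degree~$0$ on
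every vertical curve. The class of the corrected divisor is torsion in each
$\Pic(Y_N)$, since $\F$ is finite. It is then torsion in $\Pic(Y)$, by
Lemma~\ref{lem:determinacy}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Assume~$(P)$. Let $X$ be regular and satisfy~$(*)$. In view of
Lemma~\ref{lem:torsion}, Theorem~\ref{th:regular} will follow once we show
that every vertical curve $Z\subset X$ is rationally equivalent to a
combination of horizontal curves.

Let $\tau$ be a nonzero element of $\m\cO_{X,Z}$. In a regular local ring of
dimension at least~$2$ with regular parameters $y_1,y_2,\dots$, the elements
$y_1+y_2^k$ generate distinct prime ideals with regular quotients, and only
finitely many of them divide a given nonzero element. By induction,
$\cO_{X,Z}$ has a regular quotient of dimension~$1$ in which $\tau\neq 0$. This
quotient defines a surface $\Sigma\supset Z$ that is regular at the generic
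point of~$Z$ and is not contained in~$X_1$. The normalisation of~$\Sigma$ has
finitely many vertical curves. Choose a rational function on it with order~$1$
along the curve lying over~$Z$ and order~$0$ along the other vertical curves.
Its divisor gives the required relation.

For the other two theorems we use the following consequence of~$(P)$.

\begin{lem}
\label{lem:charts}
Let $A$ be as in Theorem~\ref{th:general}. Let $V$ be a regular $A$-scheme of
finite type all of whose components dominate $\Spec A$. There is a finite
subgroup $H\subset\CH_1(A)$ with the following property. Let
$Z\subset\Spec A$ be a curve and let $O'$ be a discrete valuation ring that is
finite of degree~$e$ over~$O_Z$. If $\Spec O'\to\Spec A$ lifts to~$V$, then
$e[Z]\in H$.
\end{lem}

\begin{proof}
Cover $V$ by finitely many integral affine open subsets~$V_i$. Embed each
$V_i$ as a dense open subset of an integral projective $A$-scheme~$X^i$. Let
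$H$ be generated by the push-forwards of the horizontal curves with regular
centre of all the~$X^i$. It is finitely generated by~$(P)$, and finite by
Lemma~\ref{lem:torsion} applied to $\Spec A$. A lift $\Spec O'\to V$ factors
through some~$V_i$. Its image is a horizontal curve of~$X^i$ with regular
centre, whose degree over~$Z$ divides~$e$.
\end{proof}

Let $A$ be as in Theorem~\ref{th:resolution}. Let $V\to\Spec A$ be a
resolution, which is an isomorphism over a dense open subset~$\Omega$. If a
curve $Z$ meets~$\Omega$, then $\Spec O_Z$ lifts to~$V$, so that $[Z]\in H$.
The other curves lie in the finitely many irreducible components of
$\Spec A\setminus\Omega$. The group $\CH_1$ of each of these is finitely
generated: this is clear in dimension at most~$1$, and holds otherwise by
induction on the dimension. So $\CH_1(A)$ is finitely generated. It is finite
by Lemma~\ref{lem:torsion}.

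For Theorem~\ref{th:general}, we replace resolution with Gabber's
uniformisation theorems \cite[Exp.~VII, Th.~1.1 and Exp.~IX, Th.~1.1]{ilo}.
They assert that a quasi-excellent noetherian scheme has a finite covering by
regular schemes for the alteration topology, and also for the
$\ell'$-alteration topology when the prime~$\ell$ is invertible on it. The
morphisms in these coverings are of finite type, generically finite and
maximally dominating. The first topology is generated by the Zariski coverings
and the proper surjections. The second is generated by the Nisnevich coverings
and by the proper surjections that have, above each maximal point, a maximal
point of degree prime to~$\ell$.

Any such covering $V\to Y$ has the following property. There are a dense open
subset $\Omega\subset Y$ and an integer~$e_0$ such that, for every complete
discrete valuation ring~$O$, a morphism $\Spec O\to Y$ whose image
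meets~$\Omega$ lifts to~$V$ after a finite extension of~$O$ of degree at
most~$e_0$. For the second topology, this degree can be taken prime to~$\ell$.
Indeed, this is clear for Zariski and Nisnevich coverings. For proper
surjections it follows from generic flatness and the valuative criterion. It
is preserved by composition, since the image of a nowhere dense closed subset
under a generically finite morphism is nowhere dense.

We apply Lemma~\ref{lem:charts} and the same induction as above. The first
topology shows that $n\,\CH_1(A)$ is finitely generated for some $n\geq 1$.
The second shows that $\CH_1(A)\otimes\Z_{(\ell)}$ is a finitely generated
$\Z_{(\ell)}$-module for every prime $\ell\neq p$. As $\CH_1(A)$ is torsion,
Theorem~\ref{th:general} follows.
\end{proof}

\section{Proof of Theorems~\ref{th:regular}, \ref{th:resolution}
and~\ref{th:general}}
\label{sec:proof}

In this section we prove the following result.

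\begin{thm}
\label{th:generation}
Let $X$ be a normal scheme satisfying~$(*)$. There is an integer~$\mu_0$ such
that every horizontal curve with regular centre is rationally equivalent to a
$\Z$-linear combination of horizontal curves with regular centre and with
multiplicity at most~$\mu_0$.
\end{thm}

Together with Theorem~\ref{th:bounded}, it gives~$(P)$ when $X$ is normal. The
general case of~$(P)$ follows by pushing forward from the normalisation, which
is an isomorphism over the regular locus. The main theorems then result from
Proposition~\ref{prop:reduction}.

From now on $X$ is as in Theorem~\ref{th:generation}, and $d=\dim X-1$.

\subsection{A moving lemma}

Over a Dedekind base, a statement of this kind is due to Gabber, Liu and
Lorenzini~\cite{gll13}.

\begin{lem}
\label{lem:moving}
Let $B\subset X_1$ be a closed subset of dimension at most~$d-1$. Every
horizontal curve~$Z$ with regular centre is rationally equivalent to a
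combination of horizontal curves whose centres lie outside~$B$.
\end{lem}

\begin{proof}
Put $X'=X\times_R\PP^1_R$, which has dimension $d+2$. Let $B'\subset X'$ be the
inverse image of~$B$, which has dimension at most~$d$. Lift $Z$ to a regular
curve $Z'\subset X'$ by means of~\eqref{eq:theta}, and let $s$ be its centre.
By Lemma~\ref{lem:hypersurface}, there are $d$ hypersurfaces containing~$Z'$
whose equations are part of a regular system of parameters at~$s$ and whose
intersection meets $B'$ in a finite set. Let $\Sigma$ be the irreducible
component of this intersection that contains~$s$, with its reduced structure.
It is a surface, regular at~$s$, on which $Z'$ is a Cartier divisor.

Let $T\subset\Sigma$ be a finite set of closed points that contains
$\Sigma\cap B'$ and meets every component of~$\Sigma_1$. For large~$e$, both
$\cO_\Sigma(Z')(e)$ and $\cO_\Sigma(e)$ have sections that vanish nowhere
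on~$T$. The divisors of these sections are horizontal and disjoint from~$B'$,
and their difference is linearly equivalent to~$Z'$. It remains to push
forward to~$X$.
\end{proof}

\subsection{Choice of a finite morphism to projective space}
\label{sec:projection}

Let $E=(X_1)_{\mathrm{red}}$, and let $\cJ\subset\cO_X$ be the ideal of~$E$.

\begin{lem}
\label{lem:projection}
There is a finite $R$-morphism $u:X\to\PP^d_R$ such that $E\to\PP^d_\F$ is
\'etale at the generic point of each $d$-dimensional component of~$E$.
\end{lem}

\begin{proof}
On each such component choose a closed point at which $E$ is smooth. Let
$T\subset E$ be the union of the first infinitesimal neighbourhoods of these
points. Choose $z_1,\dots,z_d\in\cO(T)$ that form a system of parameters at
each of them, put $z_0=0$, and trivialise a very ample sheaf $\cO(1)$ on~$T$.

For $i=0,\dots,d$, choose successively a large integer $e_i$ prime to~$p$ and a
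section $v_i\in H^0(X,\cO(e_i))$ that restricts to $1+z_i$ on~$T$ and vanishes
on no irreducible component of $E\cap V(v_0,\dots,v_{i-1})$. Put
$e=e_0\cdots e_d$ and $u_i=v_i^{e/e_i}$. As $\dim E\leq d$, the $u_i$ have no
common zero on~$E$, hence none on~$X$. They define a morphism
$u:X\to\PP^d_R$, which is finite because $u^*\cO(1)$ is ample. At each of the
chosen points, the differentials of $u_1/u_0,\dots,u_d/u_0$ on~$E$ are the
$(e/e_i)\,dz_i$, and these form a basis of the cotangent space.
\end{proof}

We fix such a morphism~$u$, and from now on $\cO_X(1)$ denotes $u^*\cO(1)$.
Since $X$ is normal, its singular locus is closed of dimension at most~$d-1$.
There is therefore a nonzero form $h\in\F[x_0,\dots,x_d]$, divisible by~$x_0$,
such that
\[
E^0=E\setminus u^{-1}(V(h))
\]
is contained in the regular locus of~$X$ and is finite \'etale over
$\PP^d_\F\setminus V(h)$. Let $\nu$ be its degree. Along~$E^0$, the scheme $E$
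is a regular divisor in~$X$. We also fix positive integers $a$, $c$ and~$m$
such that:
\begin{itemize}
\item $\cJ(c)$ is globally generated;
\item $u_*\cO_E$ is a quotient of $\cO_{\PP^d_\F}(-c)^{a}$;
\item $\cJ^m\subset\m\cO_X$.
\end{itemize}

\subsection{Proof of Theorem~\ref{th:generation}}

The closed subset $E\setminus E^0$ has dimension at most~$d-1$. By
Lemma~\ref{lem:moving}, we need only consider curves with centre in~$E^0$. The
theorem then follows, by induction on the multiplicity, from the next
proposition.

\begin{prop}
\label{prop:lowering}
There is a constant $\kappa$ such that every horizontal curve $Z\subset X$ with
centre in~$E^0$ is rationally equivalent to a combination of horizontal curves
with centre in~$E^0$ and with multiplicity at most $\kappa(1+\log\mu(Z))$.
\end{prop}

\begin{proof}
Put $\mu=\mu(Z)$. Below, the constants implied by the notation $O(\cdot)$
depend only on the data fixed in \S\ref{sec:projection}.

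Choose $\theta$ as in~\eqref{eq:theta}. As $u_0$ does not vanish at the centre
of~$Z$, there are polynomials $\phi_1,\dots,\phi_d\in R[t]$ of degree less
than~$\mu$ such that $u_i/u_0=\phi_i(\theta)$ in~$O_Z$. Moreover, $\theta$ is a
root of a monic polynomial of degree~$\mu$ over~$R$. Adding this polynomial
to~$\phi_1$, we make $\phi_1$ monic of degree~$\mu$. Then
$[1:\phi_1:\dots:\phi_d]$ defines a morphism $\phi:\PP^1_R\to\PP^d_R$ with
$\phi^*\cO(1)=\cO(\mu)$. Put
\[
Y=X\times_{\PP^d_R}\PP^1_R,\qquad
C=E\times_{\PP^d_R}\PP^1_R,\qquad
C^0=E^0\times_{\PP^d_R}\PP^1_R .
\]
The projection $\pi:Y\to\PP^1_R$ is finite. For a sheaf $\cF$ on~$Y$, we write
$\cF(k)=\cF\otimes\pi^*\cO(k)$. The subscheme $C\subset Y$ is defined by
$\cJ\cO_Y$ and has the same support as~$Y_1$. The element~$\theta$ embeds
$\Spec O_Z$ in~$Y$ as a horizontal curve $\widetilde Z$ with centre in~$C^0$.

In particular the form $\phi^*h$ is not zero on~$\PP^1_\F$. Let
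$W\subset\A^1_\F$ be the complement of its zero locus. Then $W$ misses at most
$\mu\deg h$ geometric points of~$\PP^1_\F$, and $C^0\to W$ is finite \'etale of
degree~$\nu$. At a closed point of~$C^0$, the scheme $Y$ is cut out by $d$
equations in the regular scheme $X\times_R\PP^1_R$ of dimension $d+2$, and one
more equation cuts out the smooth curve~$C^0$. Hence $Y$ is regular of
dimension~$2$ at every closed point of~$C^0$, and $\widetilde Z$ is a Cartier
divisor on~$Y$.

Let $y\in C^0$ be a closed point, and let $f\in\cO_{Y,y}$ restrict to a
uniformiser of $C^0$ at~$y$. Then $\cO_{Y,y}/(f)$ is a discrete valuation
ring, and its spectrum is a horizontal curve of~$Y$. We call such a curve a
\emph{lift} of~$y$. It is a Cartier divisor whose restriction to~$C$ is~$y$.
As $\cJ^m\subset\m\cO_X$, its multiplicity is at most $m\,[\F(y):\F]$. We
shall show that lifts of points of small degree generate~$\Pic(Y)$.

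\begin{lem}
\label{lem:reduced}
The group $\Pic(C)$ is generated by closed points of~$C^0$ of degree
$O(1+\log\mu)$ over~$\F$.
\end{lem}

\begin{proof}
The sheaf $\pi_*\cO_C=\phi^*u_*\cO_E$ is a quotient of $\cO(-c\mu)^a$, so that
$h^1(\cO_C)\leq ac\mu$. Let $\Gamma$ be the smooth compactification of~$C^0$,
and let $\rho:\Gamma\to C$ be the natural finite morphism. Let $\mathcal Q$ be
the cokernel of $\cO_C\to\rho_*\cO_\Gamma$, which is supported on the finite
set $C\setminus C^0$. Taking cohomology gives
\[
h^1(\cO_\Gamma)\leq ac\mu,\qquad
h^0(\mathcal Q)\leq h^0(\cO_\Gamma)+h^1(\cO_C)\leq\nu+ac\mu .
\]
So there is an effective divisor $\ff_0$ on~$\PP^1_\F$, of degree $O(\mu)$ and
with support $\PP^1_\F\setminus W$, whose ideal kills $\pi_*\mathcal Q$. Let
$\ff$ be the pull-back of $2\ff_0$ to~$\Gamma$.

Every line bundle on~$C$ is trivial on a neighbourhood of $C\setminus C^0$,
so $\Pic(C)$ is generated by the closed points of~$C^0$. A rational function
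on~$\Gamma$ that is congruent to~$1$ modulo~$\ff$ comes from a unit of~$\cO_C$
on a neighbourhood of $C\setminus C^0$, so its divisor is trivial
in~$\Pic(C)$. Thus $\Pic(C)$ is a quotient of the product of the ray class
groups modulo~$\ff$ of the connected components of~$\Gamma$. Each component
has genus $O(\mu)$ and a field of constants of degree at most~$\nu$ over~$\F$,
and $\deg\ff=O(\mu)$. We conclude by Lemma~\ref{lem:weil}.
\end{proof}

\begin{lem}
\label{lem:kernel}
Every line bundle $L$ on~$Y$ that is trivial on~$C$ is associated with a
combination of lifts of closed points of~$C^0$ of degree $O(1+\log\mu)$
over~$\F$.
\end{lem}

\begin{proof}
Let $j\geq 1$ be the least integer such that
$q^j\geq\big((m+1)c+\deg h\big)\mu$. Put
\[
g(t)=\prod_{w\in W(\F_{q^j})}(t-w)\in\F[t],\qquad k=\deg g .
\]
Then $k\geq(m+1)c\mu$. The polynomial $g$ defines a section $\sigma$ of
$\cO_C(k)$. The zero scheme of~$\sigma$ is reduced and consists of points
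of~$C^0$ of degree at most~$\nu j$.

For $i\geq 1$, the sheaf $\cJ^iL/\cJ^{i+1}L$ is a quotient of a sum of copies
of $\cO_C(-ic\mu)$, because $\cJ(c)$ is globally generated and $L$ is trivial
on~$C$. Its direct image on~$\PP^1_\F$ is therefore a quotient of a sum of
copies of $\cO(-(i+1)c\mu)$. Hence
$H^1\big(Y,(\cJ^iL/\cJ^{i+1}L)(k)\big)=0$ for $1\leq i\leq m$, and so
$H^1\big(Y,(\cJ L/\cJ^{m+1}L)(k)\big)=0$. Since $\cJ^{m+1}L\subset\m\cJ L$,
formula~\eqref{eq:rightexact} and Nakayama's lemma give
\[
H^1(Y,\cJ L(k))=0 .
\]

After identifying $L|_C$ with~$\cO_C$, we can thus lift $\sigma$ to a section
of~$L(k)$. The zero scheme of this section is finite over~$R$, and its
connected components are lifts of the zeros of~$\sigma$. The same argument
applies with $\cO_Y$ in place of~$L$. As $L=L(k)\otimes\cO_Y(k)^{-1}$, the
lemma follows.
\end{proof}

By Lemmas~\ref{lem:reduced} and~\ref{lem:kernel}, the divisor $\widetilde Z$ is
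linearly equivalent on~$Y$ to a combination of lifts of closed points of~$C^0$
of degree $O(1+\log\mu)$. The irreducible components of~$Y$ that meet $C^0$ are
surfaces. Each of these lifts, as well as~$\widetilde Z$, lies in the regular
locus of~$Y$ and on exactly one of these surfaces. Restricting the linear
equivalence to each surface and adding, we obtain the same relation in
$\CH_1(Y)$.

We push this relation forward to~$X$. The curve $\widetilde Z$ maps
birationally onto~$Z$. Each lift maps onto a horizontal curve with centre
in~$E^0$ and with multiplicity $O(1+\log\mu)$. This proves
Proposition~\ref{prop:lowering}, and with it Theorem~\ref{th:generation}.
\end{proof}

\end{document}
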